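\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title{A determinant method with derivatives,\\ with an application to cyclic covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a nonsingular form of degree $m$ in $n+1$ variables over $\F_q[T]$, with $m$ prime to $q$, and let $\ell\ge2$ divide $m$. We count the vectors of height less than $B$ at which $F$ is an $\ell$-th power. Serre's question asks for the exponent $n$. For every $q$ we obtain the exponent $n-1+\eps$ when $n,m\ge3$, and the Batyrev--Manin exponent $n+1-m+m/\ell+\eps$ when $n+1\ge 2m-m/\ell$. Outside finitely many characteristics, depending on $m$, we obtain the expected optimal exponent for every $n\geq 2$. Our tool is a determinant method which bounds the number of points on any projective variety over $\F_q(T)$ in terms of the dimension of its spaces of rational curves, with no hypothesis on $q$.
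\end{abstract}

\maketitle

\section{Introduction}

Let $K=\F_q(T)$ have characteristic $p$, and put $\cO=\F_q[T]$. Bucur, Cojocaru, Lal\'in and Pierce \cite{BCLP} asked how many points of bounded height lie in the image of a finite morphism of projective schemes over a global field. Their main theorem concerns the cyclic cover of $\PP^n_K$ given by
\[
Y:\quad y^\ell=F(x_0,\dots,x_n),
\]
where $F$ is a nonsingular form of degree $m$ over $\cO$ and $\ell\mid m$. The quantity to be estimated is
\[
N(F;b):=\#\{x\in\cO^{n+1}:\ \deg_T x_i<b \text{ for all } i,\ F(x)=y^\ell\text{ for some }y\in\cO\},
\]
with $q$ fixed and $b\to\infty$. The trivial bound is $q^{(n+1)b}$.

\subsection{Serre's question}
The analogue of a question of Serre \cite[\S13.1]{Ser} is whether
\begin{equation}\label{serre}
N(F;b)\ll q^{nb}b^{O(1)}.
\end{equation}
Browning and Vishe \cite{BV} obtained the exponent $n+1/2$ by the large sieve. The geometric sieve of \cite{BCLP} gives
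\begin{equation}\label{bclp}
N(F;b)\ll (q^b)^{n+\frac1{n+2}}\,b^{\frac{n+1}{n+2}}
\end{equation}
when $q$ is odd, $p\nmid m$, and $\ell$ is a prime dividing $q-1$. Buggenhout, Cluckers, Salberger, Santens and Vermeulen \cite{BCSSV} have since answered Serre's question over all global fields for covers of degree at least $4$, and they obtain the exponent $n-1+2/\sqrt\ell$ in degrees $\ell=2,3$. Over $\mathbb Q$, Heath-Brown and Pierce \cite{HBP} reach the exponent $n$ for smooth cyclic covers when $n\ge9$, and they save less than a further $1/2$ for larger $n$.

Much smaller exponents are known under additional hypotheses. For hypersurfaces, which include the case $\ell=m$, Lee \cite{Lee} gives an asymptotic formula when $p>m$ and $n$ is exponentially large in $m$. Sawin \cite{Saw} and Hase-Liu \cite{HL1,HL2} need only quadratically many variables, or linearly many for diagonal forms, but they assume that $p>m$ and that $q$ is large in terms of $m$.

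\subsection{Main goals}
Since $-K_Y=\cO_Y(n+1-m+m/\ell)$, and since $Y$ may contain a linear space of dimension $\lfloor n/2\rfloor$, the exponent that one hopes for is
\[
\theta_0:=\max\Big\{n+1-m+\frac m\ell,\ \Big\lfloor\frac n2\Big\rfloor+1\Big\}.
\]
We have two aims:
\begin{enumerate}
\item[(I)] to replace the exponent in \eqref{bclp} by $\theta_0+\eps$ in as wide a range as possible;
\item[(II)] to do so through a general counting theorem that holds over every finite field.
\end{enumerate}

\subsection{Main results I: counting rational points}

\begin{theorem}[Counting Rational Points on a Cyclic Cover]\label{main}
Let $q$ be a power of any prime $p$. Let $n,\ell,m\ge2$ be integers with $\ell\mid m$ and $p\nmid m$. Let $F\in\cO[x_0,\dots,x_n]$ be a form of degree $m$ defining a nonsingular hypersurface over $\overline K$. Then for every $\eps>0$,
\[
N(F;b)\ll_{q,F,\ell,\eps}q^{(\theta+\eps)b}
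\]
for each of the following values of $\theta$:
\begin{enumerate}
\item[(i)] $\theta=\max\{n+1-m+m/\ell,\ (n+1+m/\ell)/2\}$;
\item[(ii)] $\theta=n$, and also $\theta=n-1$ if $n\ge3$ and $m\ge3$;
\item[(iii)] $\theta=\theta_0$, provided that $p$ exceeds a constant $p_0(m)$ depending only on $m$.
\end{enumerate}
\end{theorem}

Part (ii) improves on \eqref{serre} by almost a full power of $q^b$ whenever $n,m\geq3$, including for double covers. Parts (i) and (ii) give the exponent $\theta_0$ for every $q$ prime to $m$ in each of three cases:
\[
n+1\ge2m-m/\ell;\qquad \ell=m\text{ and $n$ is even};\qquad n\le4.
\]
For example, the equation $x_1^m+\dots+x_m^m=x_{m+1}^m+\dots+x_{2m}^m$ has $O(q^{(m+\eps)b})$ solutions of degree less than $b$ whenever $p\nmid m$. For $m=3$ this is a theorem of Glas and Hochfilzer \cite{GH}.

The first entry of $\theta_0$ is the exponent predicted by Batyrev and Manin. The second is attained by $F=\sum_{2i<n}(x_{2i}^m-x_{2i+1}^m)$, with $x_n^m$ added if $n$ is even: take $x_{2i}=x_{2i+1}$. When $\ell=m$ and $n$ is even, the Cauchy--Schwarz inequality shows that this form attains the first entry too.

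The theorem falls short of the ideal statement in two ways. First, for each $m$ there remain finitely many pairs $(n,p)$, all with $n+1<2m-m/\ell$ and $p\le p_0(m)$, for which we do not reach $\theta_0$; we do not compute $p_0(m)$. Second, we lose a factor $q^{\eps b}$, so we do not recover the logarithmic form of \eqref{serre} when $n=2$ or $m=2$.

\subsection{Main results II: a geometric determinant method}
Give the variables $x_1,\dots,x_\nu$ positive integer degrees $e_1,\dots,e_\nu$. Fix finitely many polynomials $f\in K[x_1,\dots,x_\nu]$, each homogeneous of positive degree for this grading. Define
\begin{align*}
\Sigma_b&:=\{x\in\cO^\nu:\ \deg_T x_i\le e_ib,\ f(x)=0\text{ for all }f\},\\
\cM_g&:=\{x\in\overline K[t]^\nu:\ \deg_t x_i\le e_ig,\ f(x)=0\text{ for all }f\}.
\end{align*}
Here $t$ is a new variable, so $\cM_g$ is an affine variety over $\overline K$.

\begin{theorem}[Geometric Determinant Method]\label{general}
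For every prime power $q$, every $g\ge1$ and every $\eps>0$,
\[
\#\Sigma_b\ll q^{(g^{-1}\dim\cM_g+\eps)b},
\]
where the implied constant is independent of $b$.
\end{theorem}

The usual way to turn a dimension bound into a point count is B\'ezout's theorem; see Glas \cite{Gla}. It loses a factor $C^b$, which can exceed the trivial bound unless $q$ is large. Theorem \ref{general} has no such loss.

The proof applies the determinant method of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB} to monomials in the Hasse derivatives of $x$, where a derivative of order $k$ has weight about $k$. A typical monomial then has logarithmically more factors than the error terms can affect. This phenomenon underlies Demailly's theorem on jet differentials \cite{Dem} (see \cite{Cad} for positive characteristic) and the interpolation with hidden derivatives in \cite{BCPZZ}. Decomposing the unknowns over $K^p$ is a device used by Poonen \cite{Poo}. A degeneration by concave weights appears in \cite{HL1}, where it is applied to singular loci. Our geometric estimates build on the use of Katz's bound by Pugin \cite{Pug} and Sawin \cite{Saw}, on the reduction to lines in the style of Harris, Roth and Starr \cite{HRS}, and on the tangency argument of Beheshti and Riedl \cite{BR}.

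\subsection{Outline of the paper}
In \S\ref{prelim} we collect facts about Hasse derivatives. In \S\ref{det} we prove upper and lower bounds for a determinant, and in \S\ref{choice} we deduce Theorem \ref{general}. In \S\ref{katz} and \S\ref{lines} we bound $\dim\cM_g$ for cyclic covers. Theorem \ref{main} is assembled in \S\ref{end}.

\section{Preliminaries on function field arithmetic}\label{prelim}

In \S\S\ref{prelim}--\ref{choice} we keep the setting of Theorem \ref{general}, fix $g$, and put
\[
\sigma:=g^{-1}\dim\cM_g,\qquad e_*:=\max_i e_i.
\]
Constants may depend on these data and on $q$, but never on $b$. The letters $L,L_0,L^*,P$ denote powers of $p$.

The Hasse derivatives on $K$ are defined by $a(T+t)=\sum_kD_k(a)t^k$. They satisfy $D_jD_k=\binom{j+k}kD_{j+k}$. Write $K^L=\F_q(T^L)$. For $k<L$ the map $D_k$ is $K^L$-linear, and on $K^L$ the map $D_{aL}$ is the $a$-th Hasse derivative with respect to $T^L$. Every $x\in K^\nu$ is uniquely $\sum_{j<L}T^ju^{(j)}$ with $u^{(j)}\in(K^L)^\nu$. We call the $\nu L$ entries of $u=u(x)=(u^{(j)})_j$ the \emph{components} of $x$. Then
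\begin{equation}\label{weil}
D_{aL+k}x=\sum_{k\le j<L}\binom jkT^{j-k}D_{aL}u^{(j)}\qquad(a\geq0,\ 0\le k<L).
\end{equation}

Introduce variables $X_{i,k}$ for $1\le i\le\nu$ and $k\ge0$, viewed as the functions $x\mapsto D_kx_i$. We give $X_{i,k}$ \emph{order} $k$, \emph{degree} $e_i$ and \emph{weight} $k+e_i$.

A \emph{family of complexity $L$} is a set $\cF$ of at most $L$ polynomials of degree at most $L$ in the variables of order less than $L$, whose coefficients lie in $\cO$ and have degree at most $Lb$. For $x\in\Sigma_b$ put
\[
\cT(\cF,x):=\Big\{v\in K^\nu:\ \sum_{i,k}\frac{\partial R}{\partial X_{i,k}}(x)\,D_kv_i=0\ \text{ for all }R\in\cF\text{ with }R(x)=0\Big\}.
\]
This is a $K^L$-subspace. Its \emph{normalized dimension} $d(\cF,x):=L^{-1}\dim_{K^L}\cT(\cF,x)\in[0,\nu]$ does not change if $L$ is increased.

Each $R\in\cF$ satisfies $R(x)=\sum_{j<L}T^jR^{(j)}(u)$ for polynomials $R^{(j)}\in\F_q[T^L][u]$, which we call its components. In the coordinates $u$, the space $\cT(\cF,x)$ is the common kernel of the gradients at $u(x)$ of the components of those $R$ that vanish at $x$.

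\begin{lemma}\label{few}
If $\cF$ has complexity $L$, then $\#\{x\in\Sigma_b:d(\cF,x)\le d\}\ll_Lq^{e_*db}$.
\end{lemma}

\begin{proof}
For such $x$, the point $u(x)$ is a zero of at least $(\nu-d)L$ components with independent gradients. It therefore lies on one of $O_L(1)$ varieties of dimension at most $dL$ and degree $O_L(1)$. Each coordinate of $u(x)$ takes at most $q^{1+e_*b/L}$ values, so the Schwartz--Zippel bound gives the result.
\end{proof}

The next lemma is a form of the $p$-adic criterion for Wronskian orders \cite{SV}.

\begin{lemma}\label{orders}
Let $\cT\subseteq K^\nu$ be a $K^L$-subspace of normalized dimension $d$. There is a set $A$ of variables, $K$-linearly independent as functions on $\cT$, which contains at least $dk$ variables of order less than $k$ for every $k\ge1$.
\end{lemma}

\begin{proof}
Arrange the variables by order and then by $i$. Let $A$ consist of those that are not $K$-linear combinations of earlier ones on $\cT$, and put $A_i=\{k:X_{i,k}\in A\}$. Given $k$, increase $L$ so that $k\le L$. By \eqref{weil}, exactly $dL$ members of $A$ have order less than $L$.

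Applying $D_j$ to a linear relation shows that $h\notin A_i$ implies $h+j\notin A_i$ whenever $p\nmid\binom{h+j}h$. By Lucas' theorem, $A_i\cap[0,L)$ is a down-set for the digitwise order in base $p$. So is $[0,k)$. Down-sets in a product of chains are positively correlated, by Harris' inequality. Hence $\#(A_i\cap[0,k))\ge(k/L)\,\#(A_i\cap[0,L))$, and we sum over $i$.
\end{proof}

\begin{lemma}\label{indep}
For every $w_0$ there is an $L^*$ with the following property. For each $b\geq1$ and $G\subseteq\Sigma_b$ there is a family $\cF_G$ of complexity $L^*$ such that, whenever $x\in G$ and a set $A$ of variables is linearly independent on $\cT(\cF_G,x)$, the monomials in $A$ of weight at most $w_0$ are linearly independent on $G$.
\end{lemma}

\begin{proof}
Only finitely many variables have weight at most $w_0$. For each set $A$ of them whose monomials of weight at most $w_0$ are dependent on $G$, choose a relation $R_A\ne0$. By Cramer's rule we may take its coefficients in $\cO$, of degree $O_{w_0}(b)$. Close the collection of all $R_A$ under two operations:
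\begin{itemize}
\item taking a partial derivative;
\item replacing a nonconstant polynomial $R$ whose partial derivatives all vanish identically by the polynomials $R_j$ in the expression $R=\sum_{j<p}T^jR_j^p$.
\end{itemize}
Both operations lower the degree, so the resulting family $\cF_G$ has bounded complexity.

Let $x\in G$. Among the nonzero polynomials derived from $R_A$ that vanish at $x$, choose one, $R$, of least degree. The second operation does not apply to $R$, since every $R_j$ would vanish at $x$. So $R$ has a nonzero partial derivative, and by minimality this does not vanish at $x$. Thus $A$ is dependent on $\cT(\cF_G,x)$.
\end{proof}

Fix $L_0\le L$. For $c\in\cO^\nu$ define
\[
\phi_c(x):=D_{L_0-1}(c\cdot x)\in\F_q[T^{L_0}].
\]
We may write $\phi_c(x)=\sum_{0\le a<L/L_0}T^{aL_0}\phi_c^{(a)}(u)$, where the \emph{components} $\phi_c^{(a)}$ are linear forms over $\F_q[T^L]$.

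Let $\cF$ have complexity $L$, let $d=d(\cF,x)\ge1/L_0$, and let $\pi$ be a prime of $\cO$. We say that $(\cF,x)$ is \emph{transverse} to $(\pi,c)$ if there is a list of $\nu L$ polynomials in $u$ whose Jacobian determinant at $u(x)$ is prime to $\pi$, consisting of
\begin{itemize}
\item $(\nu-d)L$ components of members of $\cF$ that vanish at $x$;
\item the $L/L_0$ components of $\phi_c$;
\item $dL-L/L_0$ of the coordinates of $u$.
\end{itemize}
We call such a list a \emph{chart} at $x$.

\begin{lemma}\label{transverse}
Suppose that $d(\cF,x)\ge1/L_0$ and $P\ge L$. Choose $\pi$ uniformly among the primes of degree $\Delta$, and then choose $c$ uniformly modulo $\pi^P$. Then $(\cF,x)$ is transverse to $(\pi,c)$ with probability $1-O_L(bq^{-\Delta})$.
\end{lemma}

\begin{proof}
The map $v\mapsto v(T+t)$ identifies $\cT(\cF,x)\otimes_{K^L}\overline K$ with a subspace $\overline{\cT}$ of $(\overline K[t]/t^L)^\nu$. By Lemma \ref{orders}, its image modulo $t^k$ has dimension at least $dk$ for $k\le L$. Write $[t^j]$ for the coefficient of $t^j$. Up to a unipotent matrix over $\cO$, the components of $\phi_c$ are the linear forms
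\[
v\mapsto[t^{aL_0-1}](\bar c\cdot v)\qquad(1\le a\le L/L_0),
\]
where $\bar c=c(T+t)$.

Now let $\bar c$ vary over $(\overline K[t]/t^L)^\nu$. A relation among these forms whose last term is the $a$-th says that $[t^{aL_0-1}](\lambda\bar c\cdot v)$ vanishes on $\overline{\cT}$ for some $\lambda=1+\sum_{0<j<a}\lambda_jt^{jL_0}$. For fixed $\lambda$ this imposes at least $daL_0\ge a$ independent linear conditions on $\bar c$, while $\lambda$ has only $a-1$ parameters. Hence the forms are independent on $\overline{\cT}$ for generic $\bar c$.

It follows that, for a suitable list, the Jacobian determinant is a nonzero polynomial of degree $L/L_0$ in the $D_kc_i$ with $k<L$. Its coefficients lie in $\cO$ and have degree $O_L(b)$. It remains nonzero modulo $\pi$ with probability $1-O_L(bq^{-\Delta})$. The $D_kc_i$ are independent and uniform modulo $\pi$, because $c\mapsto c(T+t)$ induces an isomorphism $\cO/\pi^L\to(\cO/\pi)[t]/t^L$. The Schwartz--Zippel bound finishes the proof.
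\end{proof}

\section{Derivation of the fundamental determinant inequalities}\label{det}

\subsection{A degeneration}\label{degen}
Call $k/e_i$ the \emph{position} of $X_{i,k}$. For $a\geq0$, let \emph{block $a$} consist of the variables with position in $[ag,(a+1)g]$. Let $\Omega$ be the concave piecewise linear function that interpolates $-z^2$ at the multiples of $g$. Put $\omega(X_{i,k})=e_i\Omega(k/e_i)$, and extend $\omega$ additively to monomials.

Let $f$ be one of our equations, of degree $m_f$, and let $f_{[k]}$ be the coefficient of $t^k$ in $f\big((\sum_jX_{i,j}t^j)_i\big)$. The function $\Omega$ lies below an affine function, with equality exactly on $[ag,(a+1)g]$. So for $0\le k\le m_fg$, the monomials of $f_{[am_fg+k]}$ that use only block $a$ share one value of $\omega$, and all its other monomials have a smaller value. After a shift of indices, these block-$a$ parts are exactly the equations defining $\cM_g$. Let $I_a$ be the ideal that they generate in the polynomial ring of block $a$.

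Order monomials by weight, then by $\omega$, and then lexicographically, with the variables arranged by position and then by $i$. Given a nonempty $G\subseteq\Sigma_b$, call a monomial \emph{standard} if, as a function on $G$, it is not a $K$-linear combination of smaller monomials. Divisors of standard monomials are standard. The standard monomials of weight at most $w$ form a basis for the span on $G$ of all monomials of weight at most $w$.

\begin{lemma}\label{blocks}
There is a constant $C_1\geq1$, independent of $G$, such that a standard monomial contains at most $\dim\cM_g$ variables from any one block with exponent at least $C_1$.
\end{lemma}

\begin{proof}
The identity $D_k(f(x))=0$ expresses the vanishing on $G$ of $f_{[k]}$ plus terms of lower weight. So each generator of $I_a$ is the leading part, for weight and then $\omega$, of a polynomial vanishing on $G$. The ideal $I_a$ is homogeneous for degree and weight, and on block $a$ these two gradings determine $\omega$. Hence every bihomogeneous element of $I_a$ is such a leading part. No monomial of the lexicographic initial ideal of $I_a$ can therefore divide a standard monomial.

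Up to a shift, this initial ideal is independent of $a$, and it defines a variety of dimension $\dim\cM_g$. Any set of more than $\dim\cM_g$ variables thus supports one of its minimal generators. Take $C_1$ to be an upper bound for the exponents in these generators.
\end{proof}

\subsection{Many monomials of small degree}
We use the formula $\int_0^\infty-\log(1-e^{-z})\,dz=\zeta(2)$.

\begin{proposition}\label{upper}
There is a constant $C$ with the following property. Let $0<\xi<1/2$ and $d'>0$. Let $\beta>0$ be sufficiently small in terms of $\xi$ and $d'$, and put $w_0=\lfloor\beta^{-3}\rfloor$. Let $d\in[d',\nu]$, and let $A$ be a set containing at least $dk$ variables of order less than $k$ for every $k$. Suppose that the monomials in $A$ of weight at most $w_0$ are linearly independent on $G\subseteq\Sigma_b$. Then for some $w\le w_0$ there are $\rho$ monomials of weight $w$, linearly independent on $G$ and each of degree at most $(\sigma\log(1/\xi)+C)/\beta$, where
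\[
\log\rho\ge\beta w+\frac{d\zeta(2)-C\xi\log(1/\xi)}\beta.
\]
\end{proposition}

\begin{proof}
For a set $S$ of monomials put $Z(S)=\sum_{M\in S}e^{-\beta\wt M}$. Let $S_0$ be the set of standard monomials of weight at most $w_0$. For each $w\le w_0$, there are at least as many standard monomials of weight at most $w$ as monomials in $A$ of weight at most $w$. The $j$-th variable of $A$ has weight at most $j/d+e_*$. All monomials of weight greater than $w_0$ together contribute at most $e^{-\beta w_0/2+O(1/\beta)}=o(1)$ to $Z$. Therefore, as $\beta\to0$,
\[
\log Z(S_0)\ge\sum_{j\ge1}-\log\big(1-e^{-\beta(j/d+e_*)}\big)-o(1)=\frac{d\zeta(2)-o(1)}\beta.
\]

Put $a_0=\lceil\xi/\beta\rceil$. Let $S_1\subseteq S_0$ consist of the monomials with no variable of position less than $a_0g$. Since $S_0$ is closed under taking divisors,
\[
\log Z(S_0)-\log Z(S_1)\le\nu\sum_{1\le j\ll\xi/\beta}-\log(1-e^{-\beta j})\ll\frac{\xi\log(1/\xi)}\beta.
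\]

Choose $M\in S_1$ at random, with probability proportional to $e^{-\beta\wt M}$, and let $l_X$ be the exponent of the variable $X$ in $M$. Given the other exponents, $l_X$ has a geometric distribution restricted to an initial segment. Hence
\[
\Pr(l_X\ge1)\le e^{-\beta\wt X},\qquad \EE\,l_X\le C_1e^{-\beta\wt X}+\frac{\Pr(l_X\ge C_1)}{\beta\wt X}.
\]
A variable $X_{i,k}$ in block $a$ has weight at least $e_iag$. Writing $n_a$ for the number of $X$ in block $a$ with $l_X\ge C_1$, we obtain
\[
\EE\deg M\le O(1/\beta)+\sum_{a\ge a_0}\frac{\EE\,n_a}{\beta ag}.
\]
For $a\le1/\beta$ we use $n_a\le\sigma g$, from Lemma \ref{blocks}. For $a>1/\beta$ we use $\EE\,n_a\ll e^{-\beta a}$. This gives $\EE\deg M\le(\sigma\log(1/\xi)+O(1))/\beta$.

By Markov's inequality, $\deg M\le\EE\deg M+1$ with probability at least $1/(\EE\deg M+1)$. Restrict to these monomials, and then to the weight $w$ that contributes most to $Z$. These two steps lose only a power of $1/\beta$, which is absorbed into the stated bound.
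\end{proof}

\subsection{Divisibility of the determinant}

\begin{proposition}\label{lower}
Let $\cF$ have complexity $L\ge L_0$, let $w\geq1$, and let $P>\max(w,L)$. Suppose that $\phi_c$ is constant modulo $\pi^P$ on $G\subseteq\Sigma_b$. Suppose also that for every $x\in G$ we have $d(\cF,x)=d\ge1/L_0$ and $(\cF,x)$ is transverse to $(\pi,c)$. Let $\beta>0$ and $0<\eta<1$. Then every determinant formed by evaluating $\rho$ monomials of weight at most $w$ at $\rho$ points of $G$ has $\pi$-adic order at least
\[
(\rho-\rho')\,\frac{P\log(1/\eta)}{L_0\beta},\qquad\text{where }\ \rho'\ll_Lw^{\nu L+1}\exp\Big(\beta w+\frac{d\zeta(2)-\eta/L_0}\beta\Big).
\]
\end{proposition}

\begin{proof}
There are $O_L(1)$ possible charts. Assign one to each point of $G$, and consider the points with a given chart $\Phi$. Let $z$ be the inverse of its Jacobian determinant at $u$, so that $z$ is $\pi$-integral. For $a\ge1$ put $u_a=D_{aL}u$ and $v_a=D_{aL}(\Phi(u))$.

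By the chain rule, $v_a$ is the Jacobian matrix applied to $u_a$, plus a polynomial in $u,u_1,\dots,u_{a-1}$. In each monomial of this polynomial, either the indices sum to less than $a$, or they sum to $a$ and at least two are positive. By induction, $u_a$ is a polynomial over $\cO$ in $u,z,v_1,\dots,v_a$. It has degree at most $C_L(2a-1)$ in $(u,z)$, for a suitable constant $C_L$, and in each of its monomials the indices of the $v$'s sum to at most $a$.

Give the entries of $v_a$ weight $aL$. By \eqref{weil}, every monomial of weight at most $w$ in the $X_{i,k}$ becomes a polynomial over $\cO$, of degree $O_L(w)$ in $(u,z)$ and of weight at most $w$ in the $v_a$.

The first $(\nu-d)L$ entries of each $v_a$ are zero. The next $L/L_0$ entries, which we call \emph{special}, are constant on $G$ modulo $\pi^P$, because $D_{aL}$ commutes with multiplication by $\pi^P$ for $aL<P$. Subtract from each special entry its value at a fixed point of $G$. This preserves the bounds on degree and weight, and makes the special entries divisible by $\pi^P$.

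Put $H=\log(1/\eta)/(L_0\beta)$. We count the monomials of weight at most $w$ in the $dL$ remaining entries of the $v_a$ that have fewer than $H$ special factors. By Rankin's trick, their number is at most
\[
e^{\beta w+\eta H}\prod_{a\ge1}(1-e^{-\beta aL})^{-(dL-L/L_0)}(1-e^{-\beta aL-\eta})^{-L/L_0}.
\]
Compare the logarithms of the two products with integrals, and use
\[
\int_0^\eta-\log(1-e^{-s})\,ds\ge\eta\log(1/\eta)+\eta.
\]
The count is then at most $\exp(\beta w+(d\zeta(2)-\eta/L_0)/\beta)$.

Multiply this by the number of monomials in $(u,z)$ and by the number of charts, and call the result $\rho'$. Our matrix is the sum of a $\pi$-integral matrix of rank at most $\rho'$ and a matrix whose entries have $\pi$-adic order at least $PH$. The proposition follows by expanding the determinant.
\end{proof}

\section{Completing the proof of Theorem \ref{general}: choice of parameters}\label{choice}

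Suppose that $\#\Sigma_b\ge q^{\theta b}$ for some $\theta>\sigma$ and infinitely many $b$. We let $b\to\infty$ through these values. Fix $0<\eps<\min(1/2,\theta/3)$ so small that
\begin{equation}\label{contra}
(1-\eps)^2(\theta-3\eps)>(1+\eps)\sigma+\eps.
\end{equation}
Put $d_0=\eps/e_*$ and choose $L_0\ge1/d_0$. With $C$ as in Proposition \ref{upper}, choose $0<\eta<1/2$ so small that $\xi=\eta^{1+\eps}$ satisfies
\[
C\xi\log(1/\xi)\le\frac\eta{3L_0},\qquad C\le\eps\log(1/\eta).
\]
Finally put $\delta=\eta/(6L_0)$ and $\gamma=\eps^2\delta/(8\nu)$.

\subsection{Choosing the congruence conditions}
Let $P$ be the power of $p$ in $[\sqrt b,p\sqrt b)$, and put $\Delta=\lfloor\gamma L_0b/P\rfloor$. Choose independent random pairs $(\pi_i,c_i)$ as in Lemma \ref{transverse}, and set
\[
h_i(x):=\phi_{c_i}(x)\bmod\pi_i^P.
\]
Both $\phi_{c_i}(x)$ and $\pi_i^P$ lie in $\F_q[T^{L_0}]$ for large $b$, so $h_i$ takes at most $q^{P\Delta/L_0}\le q^{\gamma b}$ values. Independently, choose $x\in\Sigma_b$ uniformly at random. For a set $I$ of indices, let $S_I$ be the fibre of $(h_i)_{i\in I}$ in $\Sigma_b$ that contains $x$. Given the $h_i$ and $S_I$, the point $x$ is uniform in $S_I$.

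For a nonempty $S\subseteq\Sigma_b$, let $\tau_L(S)$ be the least possible average of $d(\cF,\cdot)$ over $S$, as $\cF$ ranges over the families of complexity $L$. Write $[j]=\{1,\dots,j\}$. After passing to a subsequence of $b$, all the limits
\[
\tau(j,L):=\lim_{b\to\infty}\EE\,\tau_L(S_{[j]})\in[0,\nu]
\]
exist. They are nonincreasing in $L$, and we put $\tau(j)=\inf_L\tau(j,L)$.

At least $4\nu/(\eps\delta)$ consecutive integers $J$ satisfy $\theta-3\eps\le J\gamma\le\theta-2\eps$. By telescoping, one of them has $\tau(J-1)-\tau(J)\le\eps\delta/4$. Fix this $J$, and then fix $L\ge L_0$ with
\begin{equation}\label{regular}
\tau(J-1,L)\le\tau(J)+\eps\delta/2.
\end{equation}

For each $i\le J$, let $\cF_i$ be a family attaining $\tau_L(S_{[J]\setminus\{i\}})$, chosen as a function of that set. Put $d_i=d(\cF_i,x)$. The pair $(\cF_i,x)$ is independent of $(\pi_i,c_i)$, and by symmetry $\EE\,d_i\to\tau(J-1,L)$.

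Call an outcome \emph{good} if the $\pi_i$ are distinct and, for every $i$, we have $d_i\ge d_0$ and $(\cF_i,x)$ is transverse to $(\pi_i,c_i)$. There are at most $q^{J\gamma b}$ fibres, so Lemma \ref{few} gives
\[
\Pr(d_i<d_0)\ll q^{J\gamma b+\eps b-\theta b}\le q^{-\eps b}.
\]
Together with Lemma \ref{transverse}, this shows that an outcome is good with probability $1-o(1)$.

\subsection{Choosing the set of points}
Take $\beta$ small enough for Proposition \ref{upper}, with $d'=d_0/2$, and small enough in terms of $L$ for \eqref{ratio} below. Put $w_0=\lfloor\beta^{-3}\rfloor$.

For fixed $h_1,\dots,h_J$, the families $\cF_i$ are constant on each fibre $S_{[J]}$. Partition the good points of that fibre according to the value of $(d_1,\dots,d_J)$. There are boundedly many classes $G$. Let $\cF^*$ be the union of the $\cF_i$ and of the families $\cF_G$ from Lemma \ref{indep}, taken over all these classes. It has some complexity $L^*$ independent of $b$, and it depends on $x$ only through $S_{[J]}$. Therefore $d^*:=d(\cF^*,x)$ satisfies
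\[
d^*\le d_i\quad\text{for all }i,\qquad \EE\,d^*\ge\tau(J,L^*)-o(1)\ge\tau(J)-o(1).
\]
By \eqref{regular}, the nonnegative quantity $J^{-1}\sum_i(d_i-d^*)$ has expectation at most $\eps\delta/2+o(1)$. For large $b$, it is therefore at most $\eps\delta$ in some good outcome. Fix that outcome. Then
\begin{equation}\label{most}
d_i\le d^*+\delta\quad\text{for at least $(1-\eps)J$ values of $i$.}
\end{equation}
In particular $d^*\ge d_0-\delta\ge d_0/2$. Let $G$ be the class that contains $x$.

\subsection{Comparing the two bounds}
Apply Lemma \ref{orders} to $\cT(\cF^*,x)\subseteq\cT(\cF_G,x)$, then Lemma \ref{indep}, and then Proposition \ref{upper} with $d=d^*$. We obtain $\rho$ monomials of weight $w\le w_0$ that are independent on $G$, with
\[
\log\rho\ge\beta w+\frac{d^*\zeta(2)-\eta/(3L_0)}\beta.
\]
Choose $\rho$ points of $G$ at which their determinant $\mathcal D\in\cO$ is nonzero. Since $\deg_TD_kx_i\le e_ib$ on $\Sigma_b$,
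\[
\deg_T\mathcal D\le\frac{\rho b\log(1/\eta)}\beta\big((1+\eps)\sigma+\eps\big).
\]

For each $i$ as in \eqref{most}, apply Proposition \ref{lower} to $\cF_i$ and $(\pi_i,c_i)$. Since $\delta\zeta(2)\le\eta/(3L_0)$, we have
\begin{equation}\label{ratio}
\rho'/\rho\ll_L\beta^{-3(\nu L+1)}e^{-\eta/(3L_0\beta)},\qquad\text{and so }\ \rho'\le\eps\rho
\end{equation}
by the choice of $\beta$. The primes $\pi_i$ are distinct, and $P\Delta/L_0\sim\gamma b$. Hence
\[
\deg_T\mathcal D\ge\frac{\rho b\log(1/\eta)}\beta\big((1-\eps)^2J\gamma-o(1)\big).
\]
As $J\gamma\ge\theta-3\eps$, the two bounds contradict \eqref{contra}. This proves Theorem \ref{general}.\qed

\section{Application of Katz's bound to cyclic covers}\label{katz}

From now on $k$ is an algebraically closed field whose characteristic does not divide $m$, and $k[t]_g$ is the space of polynomials of degree at most $g$. Put
\[
r=n+1,\qquad e=m/\ell,\qquad\kappa=m-e.
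\]
For a nonsingular form $F$ over $k$ we write
\[
\cM_g=\{(x,y)\in k[t]_g^r\times k[t]_{eg}:\ y^\ell=F(x)\}.
\]
By Euler's identity, $\nabla F$ vanishes only at the origin. In this section $k$ has characteristic $p>0$.

\subsection{Critical loci}
In this subsection, $H$ is any form of degree $m\ge2$, prime to $p$, in any number $r\ge1$ of variables, whose gradient vanishes only at the origin. For a linear functional $\alpha$ on $k[t]_{mg}$, let $s_H(\alpha)$ be the dimension of the critical locus of the form $x\mapsto\alpha(H(x))$ on $k[t]_g^r$. The critical locus of a form is a cone, so its dimension is upper semicontinuous in the coefficients.

\begin{proposition}\label{crit}
Let $\alpha$ be the generic point of an irreducible closed subvariety $\cA\subseteq k[t]_{mg}^\vee$ of codimension $c$. Then for every $\eps>0$,
\[
s_H(\alpha)\le rc/m+\eps g+O_{p,m,r,\eps}(1).
\]
\end{proposition}

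Let $\tau$ be transcendental over $k(\alpha)$, and put $\alpha_i=\alpha((t-\tau)^i)$. Call $i\in[0,mg]$ \emph{free} if $\alpha_i$ is transcendental over $k(\tau,\alpha_{i+1},\dots,\alpha_{mg})$. Let $\varphi(j)$ be the number of free indices less than $j$. The next lemma will ensure that enough multiples of $m$ are free.

\begin{lemma}\label{periodic}
Let $L\le mg$ be a power of $p$. There is a set $S\subseteq[0,L)$ of size $\varphi(L)$ such that $aL+j$ is free whenever $j\in S$, $a\ge1$ and $(a+1)L\le mg+1$.
\end{lemma}

\begin{proof}
Assume that $\varphi(L)>0$, and work over $k'=\overline{k(\tau,\alpha)}$. For any functional $\chi$, put $\chi_i=\chi((t-\tau)^i)$. The variety
\[
\cB=\{\chi:\ \alpha+\chi\in\cA,\ \chi_i=0\text{ for }i\ge L\}
\]
has a component of dimension $\varphi(L)$. Let $\cB^\infty$ be an irreducible component of its cone at infinity, which also has dimension $\varphi(L)$. Let $S$ be the set of $j<L$ for which the $j$-th coordinate function on $\cB^\infty$ is transcendental over $k'$ and the later coordinates. Then $\#S=\varphi(L)$.

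Fix $a\geq1$ and $\zeta\in\cB^\infty(k')$. By the definition of the cone at infinity, there are a valued extension of $k'$, an element $\varpi\ne0$ of its maximal ideal, and a point $\chi$ of $\cB$ over it, such that $\varpi^{aL}\chi$ reduces to $\zeta$. Put $\tau'=\tau-\varpi$. We have $(t-\tau')^L=(t-\tau)^L+\varpi^L$, and $\chi$ kills the multiples of $(t-\tau)^L$. Hence
\[
\chi\big((t-\tau')^{a'L+j}\big)=\varpi^{a'L}\chi\big((t-\tau')^j\big)\qquad(0\le j<L).
\]
This reduces to $\zeta_j$ if $a'=a$, and to $0$ if $a'>a$.

Suppose that $i=aL+j$ is not free. Then there is a polynomial $R$ over $k$ with $R(\tau,\alpha_i,\dots,\alpha_{mg})=0$ that remains nonzero when its second argument is replaced by an indeterminate. This identity holds on all of $\A^1\times\cA$. Apply it at $(\tau',\alpha+\chi)$ and reduce, to obtain
\[
R(\tau,\alpha_i+\zeta_j,\dots,\alpha_{aL+L-1}+\zeta_{L-1},\alpha_{aL+L},\dots,\alpha_{mg})=0\qquad\text{for all }\zeta\in\cB^\infty.
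\]
As a polynomial in $\zeta_j$, the left side is nonzero when $\zeta_{j+1}=\dots=\zeta_{L-1}=0$. Since $0\in\cB^\infty$, it is a nontrivial relation for $\zeta_j$ over the later coordinates. Thus $j\notin S$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{crit}]
Let $s_a$ be the dimension of the critical locus of $x\mapsto\alpha((t-\tau)^{am}H(x))$ on $k[t]_{g-a}^r$. Write $x=x_0+(t-\tau)x'$ with $x_0$ constant. This form becomes
\[
\alpha_{am}H(x_0)+R(x_0,x'),
\]
where $R$ involves only the $\alpha_i$ with $i>am$, and $R(0,x')$ is the form defining $s_{a+1}$. Restricting to $x_0=0$ gives $s_a\le s_{a+1}+r$.

If $am$ is free, we may write $\alpha_{am}=z^{-m}$ with $z$ transcendental over the coefficients of $R$. Replace $x_0$ by $zx_0$ and specialize $z$ to $0$. The form becomes $H(x_0)+R(0,x')$, so in this case $s_a\le s_{a+1}$.

Fix a power $\Pi\ge2m/\eps$ of $p$, where we may assume $\eps<1$. Since $0\le\varphi(L)/L\le1$, some $L=\Pi^j$ with $0\le j\le1+1/\eps$ satisfies
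\[
\varphi(\Pi L)\le\Pi\varphi(L)+\eps\Pi L.
\]
Here we assume $mg\ge\Pi^{2+1/\eps}$, since the proposition is trivial for bounded $g$. Put $a=\lfloor\Pi L/m\rfloor$. As $L$ is prime to $m$, Lemma \ref{periodic} shows that the number of free multiples of $m$ in $[0,am)$ is at least
\[
\varphi(L)(\Pi/m-1)-1\ge\varphi(am)/m-4\eps a.
\]
Therefore
\[
s_H(\alpha)=s_0\le s_a+\frac rm\big(am-\varphi(am)\big)+4r\eps a.
\]
The functional $\alpha((t-\tau)^{am}\,\cdot\,)$ is a generic point, over $\overline{k(\tau)}$, of a subvariety of $k[t]_{m(g-a)}^\vee$ of codimension $c-(am-\varphi(am))$. Induction on $g$ gives the proposition with $4r\eps$ in place of $\eps$.
\end{proof}

\subsection{The dimension bound}
We use the following special case of a theorem of Katz.

\begin{theorem}[{\cite[Theorem 4]{Kat}}]\label{katzthm}
Let $\psi$ be a nontrivial additive character of a finite field $\F$. Let $R$ be a form over $\F$ in $M\ge2$ variables, of degree $m\geq2$ prime to the characteristic. If the critical locus of $R$ in $\A^M$ has dimension $s$, then
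\[
\Big|\sum_{x\in\F^M}\psi(R(x))\Big|\ll_{m,M}|\F|^{(M+s)/2}.
\]
\end{theorem}

\begin{proposition}\label{allp}
For every $\eps>0$,
\[
\dim\cM_g\le\big(\max\{r-\kappa,(r+e)/2\}+\eps\big)g+O_{p,m,r,\eps}(1).
\]
\end{proposition}

\begin{proof}
For fixed $g$, the assertion for all nonsingular $F$ is a first-order statement about $k$. So we may take $k=\overline{\F}_p$. For a finite field $\F$ containing the coefficients of $F$,
\[
\#\cM_g(\F)=|\F|^{-mg-1}\sum_\alpha\Big(\sum_x\psi(\alpha(F(x)))\Big)\Big(\sum_y\psi(-\alpha(y^\ell))\Big).
\]
Stratify the functionals $\alpha$ by the values of $s_F(\alpha)$ and $s_{y^\ell}(\alpha)$, where the latter is formed on $k[t]_{eg}$. On an irreducible component of codimension $c$ of a stratum, Proposition \ref{crit} gives
\[
s_F(\alpha)+s_{y^\ell}(\alpha)\le(r/m+1/\ell)c+2\eps g+O(1).
\]
By Theorem \ref{katzthm}, this component contributes $O(|\F|^E)$, uniformly in $\F$, where
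\[
E=-c+\frac{r+e}2\Big(g+\frac cm\Big)+\eps g+O(1).
\]
This is linear in $c\in[0,mg+1]$. Its main term is $(r+e)g/2$ at $c=0$ and $(r-\kappa)g$ at $c=mg$. Let $|\F|\to\infty$ and apply the Lang--Weil theorem.
\end{proof}

\section{Lines on cyclic covers}\label{lines}

In this section $k$ may also have characteristic zero.

\subsection{Reduction to chains of lines}
Let $\cL\subseteq\A^r\times\A^r$ be the set of pairs $(x,x')$ for which $F(x+tx')$ is an $\ell$-th power in $k[t]$. It is closed, being the image of $\cM_1$ under a finite map, and it is stable under $\mathrm{GL}_2$.

For an irreducible closed $\cP\subseteq\cL$, let $Z$ and $Z'$ be the closures of its two projections, and put
\[
f=\dim\cP-\dim Z,\qquad f'=\dim\cP-\dim Z',\qquad\mu(\cP)=f+f'.
\]
Let $\mu$ be the maximum of $\mu(\cP)$. Let $\cC_g$ be the variety of chains $(x_0,\dots,x_g)$ with $(x_{j-1},x_j)\in\cL$ for all $j$.

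\begin{lemma}\label{chains}
We have $\dim\cM_g\le\dim\cC_g\le\mu g/2+r$ and $\dim\cC_{2g}\ge\mu g$.
\end{lemma}

\begin{proof}
Use the function $\omega$ of \S\ref{degen}, with blocks of length $1$. The initial ideal of $\cM_g$ contains a copy of the equations of $\cM_1$ on each block. Passing to the initial ideal of a homogeneous ideal preserves dimension. The zero set of this initial ideal maps to $\cC_g$ with finite fibres, which gives the first inequality.

Given a component of $\cC_g$, let $\cP_j$ and $Z_j$ be the closures of its images under $(x_{j-1},x_j)$ and $x_j$. Its dimension is at most
\[
\dim Z_0+\sum_{j=1}^g(\dim\cP_j-\dim Z_{j-1})=\frac12\sum_{j=1}^g\mu(\cP_j)+\frac{\dim Z_0+\dim Z_g}2.
\]
This gives the second inequality. For the last, choose each new link generically, alternately in an extremal $\cP$ and in its transpose.
\end{proof}

If the generic pair of $\cP$ is linearly dependent, then either one projection is zero or $f,f'\le1$. In both cases $\mu(\cP)\le r$.

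Suppose now that the generic pair is independent. Choose $y\in k[t]_e$ with $y^\ell=F(x+tx')$, and put
\begin{align*}
U&=\{u\in k^r:\ \nabla F(x+tx')\cdot u\in y^{\ell-1}k[t]_{e-1}\},\\
\cV&=\nabla F(x+tx')\cdot k^r+y^{\ell-1}k[t]_{e-1}\subseteq k[t]_{m-1}.
\end{align*}
Let $c=r-\dim U$ at the generic point of $\cP$. Then $\dim\cV=c+e$ if $y\ne0$, and $\dim\cV=c$ if $y=0$. Regarding the polynomials as binary forms, we see that $U$ depends only on the span of $x$ and $x'$.

If $y\ne0$, then $U$ is isomorphic to the tangent space of the fibre of $\cM_1$ over $(x,y(0))$. If $y=0$, then $U$ is the tangent space at $x'$ to the scheme defined by $F(x+tx')=0$ with $x$ fixed. Moreover $c\ge1$, because the binary form $y$ has a zero, and $\nabla F$ does not vanish there. Consequently
\begin{equation}\label{tangent}
f,\ f'\le r-c\le r-1.
\end{equation}

\subsection{Arbitrary characteristic}

\begin{proposition}\label{two}
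We have $\mu\le2r-2$. If $r\ge4$ and $m\ge3$, then $\mu\le2r-4$.
\end{proposition}

\begin{proof}
The first claim follows from \eqref{tangent}. For the second, note that $\kappa\ge2$, and suppose that $\mu(\cP)\ge2r-3>r$. By symmetry we may assume that $f=r-1$ and $f'\ge r-2$. We may also assume that $\cP$ is stable under scaling each factor, since enlarging it in this way decreases neither $f$ nor $f'$. By \eqref{tangent}, $f$ cannot increase, so $\cP$ is also stable under $(x,x')\mapsto(x,x'+ax)$. There are two cases.

\emph{Case 1: $\dim Z'=r-1$.} Then $\cP=Z\times Z'$ and $\dim Z\ge r-2$. The irreducible cone $Z'$ is stable under translation by the span of $Z$. Its equation therefore involves at most two linear forms, so $Z'$ is a hyperplane $W$ containing $Z$.

The map $\nabla F:\A^r\to\A^r$ is finite, so the critical locus of $F|_W$ has dimension at most $1$. Choose $x\in Z$ outside it. If $F(x)=0$, then $F(x+tx')$ has a simple root for some $x'\in W$, which is impossible. Thus $F(x)\ne0$. A formal root $F(x+tx')^{1/\ell}$ then has coefficients that are polynomials in $x'$, and on $W$ it terminates at $t^e$. Hence $F|_W$ is an $\ell$-th power. Its critical locus has dimension at least $r-2\ge2$, a contradiction.

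\emph{Case 2: $Z'=\A^r$.} Then $\dim Z\ge r-1$. We claim that the cone $\cL_z=\{z':(z,z')\in\cL\}$ has dimension at least $r-1$ for general $z$, and hence for all $z$. This is clear if $Z=\A^r$. Otherwise a general $z$ lies outside the cone $Z$. The fibre of $\cP$ over $x'=z$ lies in $Z$ and has dimension $r-2$, and adding multiples of $z$ raises this dimension by one. This proves the claim.

Choose a plane in $\PP^n$ on which $F$ is nonsingular, and let $Y'$ be the smooth cyclic cover of that plane. By the claim, every point of the plane lies on a line in the plane that lifts to $Y'$. Each lift $\Lambda$ is a smooth rational curve of degree one. Since $K_{Y'}=\cO_{Y'}(\kappa-3)$, adjunction gives $\Lambda^2=1-\kappa<0$. But there are infinitely many such curves, lying in finitely many numerical classes, and two in the same class give $\Lambda^2\ge0$.
\end{proof}

\subsection{Characteristic zero}

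\begin{proposition}\label{zero}
If $k$ has characteristic zero, then $\mu\le2\theta_0$.
\end{proposition}

\begin{proof}
Recall that $\theta_0=\max\{r-\kappa,\lfloor(r+1)/2\rfloor\}$, so $2\theta_0\ge r$. By \eqref{tangent}, we need only consider $\cP$ with generic pair independent and $c<\kappa$. Let $\cQ$ be the closure of $\mathrm{GL}_2\cdot\cP$. It has the same value of $c$. Let $f_\cQ$ be the generic fibre dimension of its first projection. We first show, adapting the argument of \cite[\S2]{BR}, that
\begin{equation}\label{br}
f_\cQ\le c+1.
\end{equation}

We have $\dim\cV<m$, and the $(m-1)$-th powers of linear forms span $k[t]_{m-1}$. So $t^{m-1}\notin\cV$ at a general point of $\cQ$. At such a point we also have either $y=0$ or $y(0)\ne0$. Let $O\subseteq[0,m-2]$ be the set of orders of vanishing at $t=0$ of the nonzero elements of $\cV$ there. Then $\#O=\dim\cV$, and some functional
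\[
\alpha=[t^{m-1}]+\sum_{j\in O}\lambda_j[t^j]
\]
vanishes on $\cV$.

Fix a general $x$ in the first projection of $\cQ$, together with $y(0)$. Let $\Gamma$ be the variety of triples $(x',y,\lambda)$ with this value of $y(0)$ for which $y^\ell=F(x+tx')$ and $\alpha(\cV)=0$. If $y=0$ generically on $\cQ$, impose that condition too. Then $\dim\Gamma\ge f_\cQ$. The variety $\Gamma$ is homogeneous when $x'$, the coefficient $y_j$ of $t^j$, and $\lambda_j$ have the positive degrees $1$, $j$ and $m-1-j$. It therefore suffices to cut $\Gamma$ down to a point by $c+1$ homogeneous equations.

If $y=0$, set all $c$ of the $\lambda_j$ equal to zero. If $y(0)\ne0$, then $O\supseteq[0,e-1]$, and we set $\lambda_j=0$ for the $c+1$ indices $j\ge e-1$ in $O$. For $a\le e-2$, the polynomial $t^ay^{\ell-1}$ has degree at most $m-2$. The conditions $\alpha(t^ay^{\ell-1})=0$ then form a triangular system with diagonal entries $y(0)^{\ell-1}$, so the remaining $\lambda_j$ vanish too. In both cases $\alpha=[t^{m-1}]$, which forces $\nabla F(x')=0$. Hence $x'=0$ and $y$ is constant. This proves \eqref{br}.

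Now let $(x,x')$ be a general point of $\cP$, and let $T\cP$ be the tangent space there. Put
\[
A=\{u:(u,0)\in T\cP\},\qquad A'=\{u:(0,u)\in T\cP\}.
\]
These spaces have dimensions at least $f'$ and $f$. In characteristic zero, tangent vectors at a general point of $\cP$ lift to $\cM_1$. Differentiating $y^\ell=F(x+tx')$ therefore shows that $A,A'\subseteq U$. Hence
\[
\mu(\cP)\le r-c+\dim(A\cap A').
\]

Let $B=(A\cap A')+\langle x,x'\rangle$. The space $B\times B$ is tangent to $\cQ$ at $(x,x')$ and is stable under $\mathrm{GL}_2$. Move $(x,x')$ to a general point of $\cQ$ by an element of $\mathrm{GL}_2$. There $0\times B$ lies in the kernel of the differential of the first projection. Generic smoothness and \eqref{br} give $\dim B\le c+1$.

If $B\ne A\cap A'$, it follows that $\mu(\cP)\le r$. If $B=A\cap A'$, then $\cP$ is tangent to the orbits of $\mathrm{GL}_2$, so $\cP=\cQ$. In that case $f=f'\le\min(c+1,r-c)\le\lfloor(r+1)/2\rfloor$.
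\end{proof}

\section{Completing the proof of Theorem \ref{main}}\label{end}

Apply Theorem \ref{general} to the equation $y^\ell-F(x)=0$, giving each $x_i$ degree $1$ and $y$ degree $e$. If $b_0$ bounds the degrees of the coefficients of $F$, then $N(F;b)\le\#\Sigma_{b+b_0}$. Hence the bound $N(F;b)\ll q^{(\theta+\eps)b}$ holds for every $\eps>0$ whenever
\[
\theta\ge\inf_g g^{-1}\dim\cM_g,
\]
with $\cM_g$ formed over $k=\overline K$. Part (i) follows from Proposition \ref{allp}. Part (ii) follows from Lemma \ref{chains} and Proposition \ref{two}.

For part (iii), fix $n$, $m$ and $\ell$. By Lemma \ref{chains} and Proposition \ref{zero}, every nonsingular $F$ over an algebraically closed field of characteristic zero satisfies
\[
\dim\cC_{2r+2}\le2\theta_0(r+1)+r.
\]
This is a first-order statement, so it also holds over all algebraically closed fields of sufficiently large characteristic. Over such a field, Lemma \ref{chains} gives $\mu(r+1)\le2\theta_0(r+1)+r$. As $\mu$ and $\theta_0$ are integers, we conclude that $\mu\le2\theta_0$, and so $\dim\cM_g\le\theta_0g+r$.

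Finally, part (i) already gives the exponent $\theta_0$ when $n+1\ge2m-m/\ell$. For each $m$, only finitely many pairs $(n,\ell)$ remain, so the lower bound on $p$ may be taken to depend on $m$ alone.\qed

\end{document}
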